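# Complex Lagrangian cylinders and polynomial integrals for systems with one and a half degrees of freedom.

Claude

*Autonomous unpublished manuscript*

*Keywords:* polynomial integral, Benney equations, complex Lagrangian manifold, action, shock formation.

*Abstract.* We show that a particle on the circle, moving in a smooth time-dependent potential, has a first integral which is polynomial in the momentum, with bounded coefficients, only if the potential is a travelling wave. This answers a question going back to Kozlov, in every degree. We also obtain breakdown in finite time for periodic hyperbolic solutions of the corresponding reductions of Benney's equations, without assuming genuine nonlinearity.

*Résumé.* Nous montrons qu'une particule sur le cercle, soumise à un potentiel dépendant du temps, n'admet une intégrale première polynomiale en l'impulsion et à coefficients bornés que si le potentiel est une onde progressive. Ceci répond, en tout degré, à une question qui remonte à Kozlov. Nous obtenons aussi la formation de singularités pour les réductions correspondantes des équations de Benney, sans hypothèse de vraie non-linéarité.

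## 0. Introduction.

Melin and Sjöstrand [MeSj] noticed that in dimension 2, the Hamilton field along a complex invariant torus may be an elliptic vector field. The Hamilton–Jacobi equation is then of Cauchy–Riemann type and has no small divisors. The tori form a holomorphic family, and the derivatives of their two actions have a non-real quotient. In that work, the torus with real actions serves to compute eigenvalues of non-selfadjoint operators. Here we apply the same ideas to a question in real dynamics, where no parameter is small.

Let $\mathbf T=\mathbf R/\mathbf Z$ and $M=\mathbf T\times\,]t_0,+\infty[$, where $-\infty\le t_0<+\infty$. Points of $M$ are written $z=(x,t)$. Consider the Hamiltonian
$$H=\tfrac12p^2+u(x,t),\qquad u\in C^\infty(M;\mathbf R).\tag{0.1}$$
Assume that
$$F(z,p)=\sum_{j=0}^nf_j(z)p^j,\qquad f_j\in C^\infty(M;\mathbf R),\quad f_n\not\equiv0,\quad n\ge1,\tag{0.2}$$
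is a first integral:
$$F_t+pF_x-u_xF_p=0.\tag{0.3}$$
There are two obvious ways in which this can happen. We may have $u_x=0$, and $F$ may have constant coefficients. Or, for some $s\in\mathbf R$ and some polynomial $P$ with constant coefficients,
$$u=U(x-st)+h(t),\qquad F=P\big(\tfrac12(p-s)^2+U(x-st)\big).\tag{0.4}$$
In these two cases we call the pair $(u,F)$ *trivial*. The question is whether a periodically forced particle can have any other polynomial integral. The answer is no, and periodicity in time can be replaced by boundedness.

**Theorem 0.1.** *Let $M=\mathbf T\times\mathbf R$. If the $f_j$ are bounded, then $(u,F)$ is trivial.*

In particular, this applies when the coefficients are periodic or quasi-periodic in $t$. If they are 1-periodic and $u_x\not\equiv0$, then $n$ is even and $s$ is rational.

Comparing the coefficients of $p^{n+1},p^n,p^{n-1}$ in (0.3) and integrating over $\mathbf T$, we find that $f_n$ and $f_{n-1}$ are constant, and that $f_{n-2}-nf_nu$ depends only on $t$. This settles the case $n=1$. For $n\ge2$ we divide by $f_n$, make a Galilean change $(x,p)\mapsto(x-at,p-a)$, and add a function of $t$ to $u$. We may therefore assume that
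$$F=p^n+nu\,p^{n-2}+f_{n-3}p^{n-3}+\dots+f_0.\tag{0.5}$$
Then (0.3) is the quasilinear system
$$\partial_tf_j+\partial_xf_{j-1}-\frac{j+1}{n}f_{j+1}\,\partial_xf_{n-2}=0,\qquad 0\le j\le n-2,\tag{0.6}$$
with $f_{-1}=f_{n-1}=0$. This is the dispersionless Lax reduction of Benney's long wave equations [Be]. Its characteristic speeds are the critical points of $F(z,\cdot)$, and the critical values are Riemann invariants. They need not be real, so the system is of mixed type. Put
$$\mathcal C=\{F(z,p);\ (z,p)\in M\times\mathbf C,\ F_p(z,p)=0\}\setminus\mathbf R.$$
In section 1 we show that $\mathcal C$ is finite under the assumptions of Theorem 0.1. That theorem is then a consequence of the next one, in which no bounds are assumed and only one time direction is used.

**Theorem 0.2.** *Let $t_0$ be arbitrary. If $\mathcal C$ is finite, then $(u,F)$ is trivial.*

For hyperbolic solutions $\mathcal C$ is empty, and we get a result on shock formation.

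**Corollary 0.3.** *Let $F_0(x,p)$ be of the form (0.5), with coefficients in $C^\infty(\mathbf T;\mathbf R)$ and with real critical points $\lambda_1(x)<\dots<\lambda_{n-1}(x)$. Assume that the ranges of any two consecutive critical values $F_0(x,\lambda_i(x))$, $F_0(x,\lambda_{i+1}(x))$ are disjoint. Assume also that $F_0$ is neither independent of $x$, nor a polynomial with constant coefficients in $\frac12p^2+u(x)$. Then the smooth solution of (0.6) with initial value $F_0$ has a finite life span, on which its $x$-derivative is unbounded.*

The problem was raised by Kozlov [Ko], who treated potentials that are trigonometric polynomials. For general doubly periodic potentials, Bialy solved it for $n=3$ in [Bi1] and for $n=4$ in [Bi2]. To our knowledge it has remained open for $n\ge5$. Bialy's proofs combine the elliptic nature of the non-real Riemann invariants with the Riccati argument of Lax [La], in a form adapted to rich systems (see Serre [Se]). That argument requires genuine nonlinearity. It holds for the two extreme speeds of (0.6), but not in general for the others. The same obstacle is discussed by Bialy and Mironov [BiMi] for geodesic flows.

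We make no use of Riccati equations. Instead we consider the complex solutions $p(z)$ of $F(z,p)=c$. By ellipticity they form a holomorphic family of Lagrangian cylinders, with two actions $A$ and $B$. A resonance zone in the real phase space travels with some mean speed $s$, and the cylinders that touch it have a real action $sA-B$. This reality persists under analytic continuation along a curve on which $F(z,\cdot)$ is real. Such a curve goes to infinity in a direction $e^{i\pi j/n}$, and there the relation forces $\operatorname{Re}p$ to stay bounded. Only the vertical direction is possible, so there is room for only one resonance.

Besides [MeSj], some ingredients have clear antecedents. The roots of $F=c$ are the classical generating functions of conservation laws for Benney's equations (see Zakharov [Za]). Gibbons and Tsarev [GiTs] described reductions of these equations by conformal maps onto slit domains. Solutions of the complex Burgers equation that become real in "frozen" regions are familiar from Kenyon–Okounkov [KeOk]. We do not know whether boundedness can be omitted from Theorem 0.1, and we give no estimate of the life span in Corollary 0.3.

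*Contents of the paper:*

0. Introduction.
1. Complex invariant cylinders and non-real critical values.
2. Caustics.
3. The leaves and their actions.
4. Continuation of a real action, and end of the proofs.

References.

## 1. Complex invariant cylinders and non-real critical values.

From now on $F$ is of the form (0.5) with $n\ge2$, and $p$ may be complex. We write $\mathbf C_+$ for the open upper half-plane.

Let $p=p(z,c)$ be a locally defined simple root of $F(z,p)=c$. It is smooth in $z$ and holomorphic in $c$. Since $d_zF=-F_p\,d_zp$, equation (0.3) gives
$$p_t+pp_x+u_x=0.\tag{1.1}$$
Equivalently, the form
$$\omega=p\,dx-(\tfrac12p^2+u)\,dt\tag{1.2}$$
is closed. The graph of $p$ is thus a Lagrangian surface, on which the Hamilton field is $\partial_t+p\,\partial_x$. This field is elliptic exactly where $p$ is non-real. Differentiating in $c$, we get a second closed form,
$$\partial_c\omega=\frac{dx-p\,dt}{F_p}.\tag{1.3}$$

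A *critical point* is a point $(z,p)\in M\times\mathbf C$ where $F_p=0$. At such a point (0.3) says that
$$d_zF=F_x\,(dx-p\,dt).\tag{1.4}$$
Let $p_0$ be a zero of order $\nu$ of $F_p(z_0,\cdot)$. For $z$ near $z_0$, let $\lambda_1(z),\dots,\lambda_\nu(z)$ be the nearby zeros, and put $r_i(z)=F(z,\lambda_i(z))$. We have $|\lambda_i-p_0|=\mathcal O(|z-z_0|^{1/\nu})$, and
$$F(z_0,\lambda_i)-F(z_0,p_0)=\mathcal O(|\lambda_i-p_0|^{\nu+1}).$$
It follows that
$$r_i(z)=F(z_0,p_0)+d_zF(z_0,p_0)(z-z_0)+o(|z-z_0|).\tag{1.5}$$

**Lemma 1.1.** *The following are equivalent:*

*(a) $\mathcal C$ is finite.*

*(b) $\mathcal C$ has Lebesgue measure zero in $\mathbf C$.*

*(c) $d_zF=0$ at every critical point with $p\notin\mathbf R$.*

*When they hold, every element of $\mathcal C$ is a critical value of $F(z,\cdot)$ for every $z$.*

**Proof.** Clearly (a) implies (b). Suppose that (c) fails at $(z_0,p_0)$. By (1.4), $d_zF(z_0,p_0):\mathbf R^2\to\mathbf C$ is bijective. Take $\epsilon>0$ small, and then $c$ sufficiently close to $F(z_0,p_0)$. By (1.5), the continuous function $\prod_i(r_i(z)-c)$ has winding number $\pm\nu$ along $|z-z_0|=\epsilon$, so it vanishes inside this circle. The critical values therefore fill an open set, and (b) fails.

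Assume (c). Along a smooth path in $M$, any critical point over the starting point can be followed continuously. By (1.5), its critical value has derivative zero wherever that value is non-real. If the value is non-real at the start, it is therefore constant along the path. This proves the last assertion, and hence (a). #

The next proof is a non-compact version of the argument in [MeSj], section 1, Appendix B, which gives a flat structure to a surface with an elliptic vector field. We use the Stoïlow factorization ([AsIwMa], chapter 5): a non-constant quasiregular map is a quasiconformal homeomorphism followed by a holomorphic map. We also use that a quasiconformal image of $\mathbf C$ or of $\mathbf C^*=\mathbf C\setminus\{0\}$ has the same conformal type.

**Proposition 1.2.** *If $M=\mathbf T\times\mathbf R$ and the $f_j$ are bounded, then $\mathcal C$ is finite.*

**Proof.** By Sard's theorem, almost every non-real $c$ is a regular value of $F:M\times\mathbf C_+\to\mathbf C$. Fix such a $c$. Let $L\subset M\times\mathbf C_+$ be the surface $F=c$, and let $\pi:L\to M$ be the projection.

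On $L$, both $p$ and $F_p$ are bounded. Since $F$ is real for real $p$, we also have $|\operatorname{Im}c|\le\mathcal O(1)\operatorname{Im}p$ there. Thus $p$ stays in a compact subset of $\mathbf C_+$, and $\pi$ is proper with finite fibers.

By (0.3), the relation $dF=0$ on $L$ reads
$$F_x\,(dx-p\,dt)+F_p\,(dp+u_x\,dt)=0.$$
By (1.4) and the choice of $c$, the functions $F_x$ and $F_p$ have no common zero on $L$. We can therefore define a smooth form on $L$ by
$$\vartheta=\frac{dx-p\,dt}{F_p}=-\frac{dp+u_x\,dt}{F_x}.\tag{1.6}$$
Where $F_p\neq0$, the map $\vartheta:TL\to\mathbf C$ is bijective because $p$ is non-real. Where $F_p=0$, we have $d\pi=0$. The tangent plane is then the $p$-plane, and $\vartheta=-dp/F_x$ is again bijective. Since $\pi$ has finite fibers, the set where $F_p\ne0$ is dense in $L$. So $\vartheta$ is closed, by (1.3).

The local primitives $w$ of $\vartheta$ are thus coordinates on $L$, related by translations. On all of $L$ we have
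$$dx-p\,dt=F_p\,dw.\tag{1.7}$$
This gives $|d\pi|\le\mathcal O(1)|dw|$. As $\pi$ is proper, the flat metric $|dw|$ is complete. Every component $L'$ of $L$ is consequently a quotient of $\mathbf C$ by a discrete group of translations.

Identify $M$ with $\mathbf C/\mathbf Z\simeq\mathbf C^*$ by means of $\xi=x-it$. Then (1.7) yields
$$|\partial_{\bar w}\xi|=\Big|\frac{p-i}{p+i}\Big|\,|\partial_w\xi|,$$
so $\pi$ is quasiregular. It maps $L'$ properly onto $M$, so $L'$ is not compact. After a quasiconformal change of variable, $\pi|_{L'}$ becomes a proper holomorphic map from $\mathbf C$ or $\mathbf C^*$ to $\mathbf C^*$. There is no such map from $\mathbf C$, and those from $\mathbf C^*$ are monomials. Hence $\pi$ is an unramified covering.

The number of distinct roots of $F(z,\cdot)=c$ in $\mathbf C_+$ is therefore independent of $z$. So is their number counted with multiplicity, since no root can cross $\mathbf R$. The two numbers agree when $z$ is a regular value of $\pi$. Thus all the roots in $\mathbf C_+$ are simple, for every $z$.

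The roots in the lower half-plane are the conjugates of the roots of $F=\bar c$ in $\mathbf C_+$. We conclude that almost every $c$ lies outside $\mathcal C$, and apply Lemma 1.1. #

## 2. Caustics.

In sections 2–4 we assume that $\mathcal C$ is finite, so that (c) of Lemma 1.1 holds. After a translation in time, we may assume that $t_0<0$.

We call a real number $c$ *regular* if there is no critical point at which $F=c$ and $d_zF=0$. Sard's theorem, applied to $\operatorname{Re}F$ on $M\times\mathbf C$, shows that almost every real number is regular.

**Lemma 2.1.** *Let $c$ be regular, and let $p_0$ be a multiple root of $F(z_0,\cdot)=c$. Then $p_0$ is real, and $F_x\neq0$, $F_{pp}\neq0$ at $(z_0,p_0)$.*

**Proof.** The first two claims follow from (c) and (1.4). By (c) again, all critical points near $(z_0,p_0)$ have real $p$.

Suppose that $F_p(z_0,p)=a(p-p_0)^\nu+\dots$ with $a\ne0$ and $\nu\ge2$. Differentiating (0.3) in $p$, we get
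$$(\partial_t+p_0\partial_x)F_p=-F_x\neq0\quad\text{at }(z_0,p_0).$$
Put $z_\epsilon=z_0+\epsilon(p_0,1)$. As $\epsilon\to\pm0$,
$$|\epsilon|^{-1}F_p(z_\epsilon,\,p_0+|\epsilon|^{1/\nu}w)\longrightarrow aw^\nu\mp F_x(z_0,p_0),$$
locally uniformly in $w$. For one of the two signs the limit has a non-real zero. By Hurwitz's theorem there are then non-real critical points arbitrarily close to $(z_0,p_0)$, a contradiction. #

In the situation of the lemma, $p_0$ continues to a smooth real critical point $\lambda(z)$. Its critical value $r(z)$ satisfies $dr=F_x(dx-\lambda\,dt)\ne0$. For $z$ near $z_0$ and real $c'$ near $c$, the equation $F(z,\cdot)=c'$ has two roots near $p_0$, and
$$\text{these roots are real if and only if }\ (c'-r(z))F_{pp}\ge0.\tag{2.1}$$

The set $\{F=c,\ F_p=0\}$ is therefore locally a graph over the $t$-axis, along which $dx/dt=p$. It is closed, and bounded over compact time intervals. Hence it is a finite disjoint union of curves
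$$t\mapsto(y(t),t,\dot y(t)),\qquad t_0<t<+\infty.\tag{2.2}$$
We call these curves the *caustics* of level $c$. Each of them exists for all times, and $F_{pp}$ has a constant sign along it.

**Proposition 2.2.** *The $f_j$, and in particular $u$, are bounded on $M$.*

**Proof.** Let $\varrho(z)$ be the largest modulus of a critical value of $F(z,\cdot)$, and let $R=\max_x\varrho(x,0)$. By Lemma 1.1, $|c|\le R$ for all $c\in\mathcal C$.

If $\varrho>R$ somewhere, then the continuous function $\varrho$ takes all values in some interval $]R,R'[$. So there is a real regular $c$, with $|c|>R$, which is a critical value of some $F(z,\cdot)$. The corresponding caustic reaches $t=0$, contrary to the definition of $R$. Thus $\varrho\le R$ on $M$.

It remains to see that polynomials $p^n+\sum_{j\le n-2}f_jp^j$ with bounded critical values have bounded coefficients. Otherwise, rescale an unbounded sequence by $F\mapsto\epsilon^nF(p/\epsilon)$ and pass to a limit. We obtain such a polynomial, different from $p^n$, whose critical values all vanish. But a polynomial with this last property has only one distinct root, and here that root must be $0$. #

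## 3. The leaves and their actions.

By Proposition 2.2, for large $|p|$ and uniformly in $z$, we can define $\kappa=F^{1/n}$ and invert it:
$$\kappa(z,p)=p+\frac up+\mathcal O(p^{-2}),\qquad p(z,\kappa)=\kappa-\frac u\kappa+\mathcal O(\kappa^{-2}).\tag{3.1}$$
Here $\kappa$ is real when $p$ is real. In particular, for large $|c|$ all roots of $F=c$ are single-valued functions on $M$.

Over $M\times(\mathbf C\setminus(\mathbf R\cup\mathcal C))$, the roots in $\mathbf C_+$ form a finite covering. Every $c\notin\mathbf R\cup\mathcal C$ can be joined to a large value without meeting $\mathbf R\cup\mathcal C$, so this covering is trivial over $M\times\{c\}$. Thus each point of $M\times\mathbf C_+$ where $F=c\notin\mathbf R\cup\mathcal C$ lies on the graph of a unique smooth solution $p:M\to\mathbf C_+$ of $F(z,p(z))=c$. We call these solutions *leaves*. Locally in $c$, they are holomorphic functions of $c$ with values in $L^\infty(M)$.

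Suppose that $c$ moves in a disc $|c-c_0|\le\epsilon$, and that a root $p$ follows it continuously. Then $p$ stays within $\epsilon^{1/n}$ of the set of roots of $F(z,\cdot)=c_0$. By connectedness,
$$p\ \text{ varies by at most }\ 2n\,\epsilon^{1/n}.\tag{3.2}$$

Choose $\epsilon_0>0$ so that the strips $0<\pm\operatorname{Im}c<\epsilon_0$ do not meet $\mathcal C$. Over these two strips the leaves form finitely many single-valued families $p_\sigma(z,c)$. By (3.2), each family extends continuously to real $c$, uniformly in $z$. The limits will also be called leaves. They are continuous roots of $F=c$ with $\operatorname{Im}p\ge0$. Their forms (1.2) have $C^1$ primitives on the universal covering of $M$.

For every $z$, the maximum principle for $\operatorname{Im}F(z,\cdot)$ shows that
$$\{p\in\mathbf C;\ F(z,p)\in\mathbf R\}\ \text{ contains no simple closed curve.}\tag{3.3}$$
The curve $\mathbf R\ni c\mapsto p_\sigma(z,c)$ is injective. By (3.3) it cannot leave the real axis and then return to it. Hence
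$$R_\sigma(z)=\{c\in\mathbf R;\ p_\sigma(z,c)\in\mathbf R\}\ \text{ is an interval, possibly empty.}\tag{3.4}$$

We next define the actions. Let $\operatorname{LIM}$ denote the limit of bounded sequences, indexed by $T\in\mathbf N$, along a fixed free ultrafilter. For bounded continuous $f$, put
$$\langle f\rangle=\operatorname{LIM}\frac1T\int_0^T\!\!\int_0^1f\,dx\,dt.$$
This is a positive linear functional of norm 1. For a leaf $p$, put
$$A=\langle p\rangle,\qquad B=\langle\tfrac12p^2+u\rangle,\qquad J_s=sA-B\quad(s\in\mathbf R).$$
Since $\omega$ is closed, $A=\int_0^1p(x,t)\,dx$ for every $t$. In particular, $\operatorname{Im}A>0$ unless the leaf is real everywhere. For the leaves $p(\cdot,\kappa)$ in (3.1), we get
$$A=\kappa+\mathcal O(\kappa^{-1}),\qquad B=\beta(\kappa):=\langle\tfrac12p(\cdot,\kappa)^2+u\rangle=\tfrac12\kappa^2+\mathcal O(\kappa^{-1}).\tag{3.5}$$

The *speed* of a curve $x=y(t)$ with bounded derivative is $\operatorname{LIM}y(T)/T$, where $y$ is lifted to $\mathbf R$. Two such curves that are disjoint in $M$ have the same speed, since the difference of their lifts is bounded.

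Part (b) of the next lemma plays the role of the relation $\operatorname{Im}(dI_2/dI_1)\neq0$ in [MeSj].

**Lemma 3.1.** *(a) Let $\gamma$ be a $C^1$ curve $x=y(t)$ with bounded derivative and speed $s$. For every leaf,*
$$\operatorname{LIM}\frac1T\int_{\gamma\cap\{0\le t\le T\}}\omega=J_s.$$

*(b) For two leaves $p_1,p_2$, with actions $A_1,B_1$ and $A_2,B_2$,*
$$\operatorname{Im}\big(\overline{(A_1-A_2)}\,(B_1-B_2)\big)=\tfrac12\big\langle|p_1-p_2|^2\operatorname{Im}(p_1+p_2)\big\rangle.\tag{3.6}$$

**Proof.** A primitive of $\omega$ can be written
$$S=Ax+S_0(t)+\widetilde S(x,t),$$
where $\widetilde S$ is bounded, 1-periodic in $x$, and of mean zero in $x$. Then $S_0'=-\int_0^1(\frac12p^2+u)\,dx$, and (a) follows.

By uniform approximation it suffices to prove (b) for smooth leaves. Let $S$ now be a primitive of $\omega_1-\omega_2$, decomposed in the same way. Then $S_x=p_1-p_2$ and $-S_t=\frac12(p_1+p_2)S_x$. So the right hand side of (3.6) is $-\operatorname{Im}\langle\overline{S_x}S_t\rangle$. An integration by parts gives
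$$\operatorname{Im}\int_0^1\overline{S_x}\,S_t\,dx=\operatorname{Im}\big(\overline{(A_1-A_2)}\,S_0'\big)+\frac12\frac d{dt}\operatorname{Im}\int_0^1\overline{\widetilde S_x}\,\widetilde S\,dx.$$
The last integral is bounded, so its derivative has mean zero. Since $\langle S_0'\rangle=-(B_1-B_2)$, we get (3.6). #

Now let $c$ be real and regular, and let $p=p_\sigma(\cdot,c)$. We call this leaf *mixed* if it is real at some points and non-real at others.

We say that a caustic (2.2) of level $c$ *borders* $p$ if $p(y(t),t)=\dot y(t)$ for some $t$. The equality then holds for all $t$. Indeed, the set where it holds is closed, and it is open because the double root is the only root nearby.

If a caustic borders $p$, then (2.1) shows that $p$ is real on one side of it and non-real on the other, so $p$ is mixed. Conversely, let $z$ be a boundary point of the set where $p$ is non-real. Then $p(z)$ is real and is a limit of pairs of distinct conjugate roots. It is therefore a multiple root, and lies on a caustic which borders $p$.

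Along a bordering caustic, $\omega$ is real. If $s$ is the speed of the caustic, Lemma 3.1 (a) gives
$$J_s\in\mathbf R,\qquad\text{that is,}\qquad s=\frac{\operatorname{Im}B}{\operatorname{Im}A}.\tag{3.7}$$
We call this number the speed of the mixed leaf. Let $\Theta$ be the set of speeds of all mixed leaves of regular levels.

**Lemma 3.2.** *$\Theta$ is finite.*

**Proof.** Fix $\sigma$. Suppose that a caustic with $F_{pp}<0$ borders $p_\sigma(\cdot,c)$, and let $z$ lie on its projection to $M$. Then $p_\sigma(z,c)$ is real. By (2.1), $p_\sigma(z,c')$ is non-real for $c'$ slightly larger than $c$. By (3.4), $c=\max R_\sigma(z)$.

Two such caustics of different levels therefore have disjoint projections, and hence the same speed. Two of the same level have the same speed by (3.7). When $F_{pp}>0$, the same argument applies with $\min R_\sigma(z)$. So each family $\sigma$ contributes at most two elements to $\Theta$. #

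## 4. Continuation of a real action, and end of the proofs.

Fix $z_0\in M$, and put
$$\mathcal G=\{\zeta\in\mathbf C_+;\ F(z_0,\zeta)\in\mathbf R\}.$$
This is a finite graph with analytic edges. For $\zeta\in\mathbf C_+\setminus\mathcal G$, let $A(\zeta)$ and $B(\zeta)$ be the actions of the leaf through $(z_0,\zeta)$. These functions are holomorphic. The finitely many points where $F(z_0,\zeta)\in\mathcal C$ are removable singularities, since $A$ and $B$ are locally bounded.

Near a point of $\mathcal G\cup\mathbf R$, the set $\mathbf C_+\setminus\mathcal G$ consists of finitely many curvilinear sectors. Each is mapped bijectively by $F(z_0,\cdot)$ onto a half-disc. In each sector the leaves belong to a single family $p_\sigma$, so $A$ and $B$ extend continuously to the closed sector.

We study their jumps across $\mathcal G$. Let $\zeta\in\mathcal G$ be a point where $c=F(z_0,\zeta)$ is regular. Such points are dense in $\mathcal G$. By Lemma 2.1, $\zeta$ is a simple root, so there are exactly two limiting leaves $p_+$ and $p_-$, both equal to $\zeta$ at $z_0$.

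Let $\Omega$ be the component of $\{\operatorname{Im}p_+>0\}$ that contains $z_0$. On $\Omega$ the root $p_+$ is simple, so $p_-=p_+$ there. If $\Omega=M$, there is no jump.

Otherwise, a boundary point of $\Omega$ gives a caustic which borders both $p_+$ and $p_-$. Let $s\in\Theta$ be its speed. The two forms $\omega$ agree along the caustic, so Lemma 3.1 (a) shows that the two leaves have the same real value of $J_s$. Thus
$$B_+-B_-=s(A_+-A_-),$$
and the left hand side of (3.6) vanishes. Since
$$|\operatorname{Im}p_+-\operatorname{Im}p_-|^3\le|p_+-p_-|^2\operatorname{Im}(p_++p_-),$$
Hölder's inequality gives $\operatorname{Im}A_+=\operatorname{Im}A_-$. It follows that $\operatorname{Im}B_+=\operatorname{Im}B_-$ as well.

By density, $\operatorname{Im}A$ and $\operatorname{Im}B$ have no jump across any edge of $\mathcal G$. Hence they extend continuously to $\mathbf C_+$. Moreover $\operatorname{Im}A>0$ there, because each leaf involved is non-real at $z_0$. This proves the first two parts of the following statement.

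**Proposition 4.1.** *(a) The function $V=\operatorname{Im}B/\operatorname{Im}A$ extends continuously to $\mathbf C_+$.*

*(b) At a point $\zeta\in\mathcal G$ of regular level, either $A$ and $B$ have no jump, or $s=V(\zeta)$ belongs to $\Theta$ and $J_s$ has no jump.*

*(c) For every $s\in\mathbf R$, the function $J_s$ extends holomorphically to a neighborhood of $\{\zeta\in\mathbf C_+;\ V(\zeta)=s\}$.*

**Proof of (c).** Since $\Theta$ is finite, $V$ takes no value in $\Theta\setminus\{s\}$ in some neighborhood of this set. By (b) and density, $J_s$ is continuous in that neighborhood. It is holomorphic off the analytic arcs of $\mathcal G$, and hence everywhere in the neighborhood by Morera's theorem. #

We can now carry out the continuation to infinity.

**Proposition 4.2.** *$\Theta\subset\{0\}$.*

**Proof.** Let $s$ be the speed of a mixed leaf $p_\sigma(\cdot,c_0)$, with $c_0$ regular. Choose $z_0$ where this leaf is non-real. By (2.1) there is also a point $z_1$ where it is a simple real root. For real $c$ close to $c_0$, the leaf $p_\sigma(\cdot,c)$ is still non-real at $z_0$ and real at $z_1$. If $c$ is regular, the leaf is therefore mixed, and its speed belongs to the finite set $\Theta$. By continuity of $V$, we conclude that $V=s$ on a small arc $c\mapsto p_\sigma(z_0,c)$ of $\mathcal G$.

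At every point, $\mathcal G$ is a union of non-singular analytic arcs crossing transversally. Let $\ell\subset\mathcal G$ be the maximal analytic continuation of our arc in $\mathbf C_+$, going straight through the crossings.

We claim that $V=s$ on all of $\ell$. Suppose that $V=s$ on a subarc with an endpoint $\zeta_1\in\mathbf C_+$. Then $V(\zeta_1)=s$, so $J_s$ is holomorphic near $\zeta_1$ by Proposition 4.1 (c). The function
$$\operatorname{Im}J_s=(s-V)\operatorname{Im}A$$
is then real-analytic along $\ell$ near $\zeta_1$. It vanishes on one side of $\zeta_1$, and hence on both. This proves the claim.

By (3.3), $\ell$ is not closed and cannot have both ends on $\mathbf R$. So one end goes to infinity. Along that end, $\kappa=\kappa(z_0,\zeta)$ lies in $\mathbf C_+$ and $\kappa^n$ is real. Thus $\arg\kappa=\pi j/n$ for a fixed integer $j$ with $0<j<n$. By (3.5),
$$0=\operatorname{Im}J_s=(s-\operatorname{Re}\kappa)\operatorname{Im}\kappa+\mathcal O(|\kappa|^{-1}).$$
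Consequently $\operatorname{Re}\kappa=|\kappa|\cos(\pi j/n)$ tends to $s$ as $|\kappa|\to\infty$. This is possible only if $2j=n$ and $s=0$. #

**Proof of Theorems 0.1 and 0.2.** By Proposition 1.2, it suffices to prove Theorem 0.2. Let $z_0\in M$ be arbitrary. By Propositions 4.1 (b) and 4.2, the function $B=-J_0$ has no jump across $\mathcal G$. It is therefore holomorphic in $\mathbf C_+$.

Let $\zeta$ be real, with $F(z_0,\zeta)$ regular. Every limiting leaf at $\zeta$ is real at $z_0$. So it is either real everywhere, or mixed with speed $0$. In both cases $\operatorname{Im}B=0$. Such $\zeta$ are dense in $\mathbf R$. Moreover, $B$ is continuous in each closed sector, and its limits from adjacent sectors agree. Hence $\operatorname{Im}B$ tends to $0$ at every real point.

By Schwarz reflection, $B$ extends to an entire function. By (3.1) and (3.5), for large $\zeta$ we have
$$B(\zeta)=\beta(\kappa(z_0,\zeta))=\tfrac12\zeta^2+u(z_0)+\mathcal O(\zeta^{-1}).$$
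Liouville's theorem shows that the remainder vanishes. Since $\beta$ does not depend on $z_0$, we have proved that
$$H(z,p)=\beta(\kappa(z,p))\quad\text{for all }z\in M\text{ and all large }|p|.\tag{4.1}$$

The function $\kappa$ satisfies (0.3), so $H$ does too. This means that $u_t=0$. Furthermore, $\sqrt{2\beta(\kappa)}=\kappa+\mathcal O(\kappa^{-2})$ is invertible near infinity. By (4.1), $F=\kappa^n$ is therefore a function of $\sqrt{p^2+2u(x)}$ alone. In particular $F_t=0$, and if $u$ is constant then $F$ has constant coefficients.

Suppose that $u$ is not constant. The even and odd parts of $F$ in $p$ are both integrals of the autonomous Hamiltonian $H$. The odd part vanishes for $p=0$. Every trajectory in the non-empty open set $\{H<\max u\}$ reaches or approaches $p=0$, so the odd part vanishes on that set. The leading coefficient of a non-zero polynomial integral is a constant, as noted before (0.5). Hence the odd part is identically zero.

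For the same reason, we can lower the degree of an even integral by subtracting a constant multiple of a power of $H$. Repeating this, we get $F=P(H)$. When the normalizations leading to (0.5) are undone, this becomes (0.4). #

**Proof of Corollary 0.3.** We use the standard existence theorem for strictly hyperbolic systems in one space variable ([Hö], chapter 4). Smooth periodic data give a unique local smooth solution. It can be continued as long as it stays in a compact subset of the strictly hyperbolic region and its $x$-derivative stays bounded.

By (1.4), each critical value $r_i$ is constant along the curves $\dot x=\lambda_i$, so it remains in its initial range. The coefficients then remain bounded, as in the proof of Proposition 2.2. Consecutive critical points stay uniformly apart, because their critical values do. The solution therefore stays in a compact subset of the strictly hyperbolic region. If its life span is finite, its $x$-derivative is unbounded.

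If the life span were infinite, Theorem 0.2 would apply with $t_0=0$ and $\mathcal C=\emptyset$. The solution would then be trivial, with $s=0$ in (0.4) because $f_{n-1}=0$. Letting $t\to0$, we would find that $F_0$ is of one of the two excluded forms. #
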